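\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
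\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Log terminal singularities as quotients]{On log terminal surface singularities as quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every log terminal surface is the coarse moduli space of a
canonical regular algebraic stack with finite stabilizers. This holds in every
characteristic, equal or mixed, and for arbitrary residue fields. In particular,
every log terminal surface singularity has a finite cover by a regular local
ring, and this includes the rational double points of mixed characteristic
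$(0,2)$, $(0,3)$, and $(0,5)$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}

\section{Introduction}

Over the complex numbers, the rational double points (RDPs) are the quotients of
the plane by finite subgroups of $\SL_2$, which go back to Klein \cite{Klein}.
More generally, a normal surface singularity is log terminal if and only if it
is a quotient singularity \cite{Kawamata}. Much of what is known about these
singularities is proved on the smooth cover.

Over an algebraically closed field of characteristic $p\geq7$, log terminal
surface singularities are still quotient singularities, provided that one uses
finite linearly reductive group schemes \cite{Hara, Hashimoto, LS14, LRQ}.
Liedtke and Satriano \cite{LS25} determined the RDPs that arise from such
subgroup schemes of $\SL_2$ over a perfect field. However, finite group schemes
do not suffice in general. The RDP of type $E_8^0$ in characteristic $3$ is not
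a quotient singularity in the sense of \cite{Torsors}, where arbitrary finite
group schemes are allowed. Over the real numbers, the local ring of
$x^2+y^2+z^2=0$ is not even a subring of $\mathbb{R}[[u,v]]$.

One can ask for less, namely for a finite cover by a regular scheme. Artin
\cite{Artin} found such a cover for every RDP over an algebraically closed field
by going through the list of equations. Carvajal-Rojas, Ma, Polstra, Schwede,
and Tucker \cite{CMPST} did so for strictly henselian RDPs of mixed
characteristic $(0,p)$ with $p>5$, see also Hayashi \cite{Hayashi}. Their proof
also rests on a list of equations, and it leaves open the cases $p=2,3,5$.

In this article, we show that all log terminal surface singularities are
quotient singularities once we quotient by proper actions of $\GL_n$. By a
\emph{surface}, we mean an integral, normal, and excellent Noetherian scheme of
dimension two. It need not be defined over a field.

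\begin{Definition}\label{def:presentation}
A \emph{quotient presentation} of a surface $X$ is a regular integral scheme
$Z$ that is affine, surjective, and of finite type over $X$, together with an
action of some $\GL_n$ over $X$, such that
\begin{enumerate}
\item[(Q1)] the morphism $\GL_n\times Z\to Z\times_XZ$ is finite and surjective, and
\item[(Q2)] $Z\to X$ is a $\GL_n$-torsor outside finitely many points of
codimension two.
\end{enumerate}
\end{Definition}

By (Q1), the stabilizers are finite group schemes and the geometric fibers of
$Z\to X$ are single orbits. Our main result is as follows.

\begin{Theorem}\label{thm:main}
Every log terminal surface $X$ has a quotient presentation $Z$. The stack
$$
\cX\,:=\,[Z/\GL_n]
$$
depends only on $X$, up to unique isomorphism. It is regular and has finite
diagonal, its coarse moduli space is $X$, and $\cX\to X$ is an isomorphism over
the regular locus of $X$.
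\end{Theorem}

We call $\cX$ the \emph{canonical stack} of $X$. For quotients by finite groups
of order prime to the characteristic, it is due to Vistoli \cite{Vistoli}, and
for linearly reductive quotients, it is due to Satriano \cite{Satriano}. In
general, $\cX$ is neither tame nor Deligne--Mumford.

\begin{Corollary}\label{cor:cover}
Let $R$ be a two-dimensional excellent and henselian log terminal local ring,
for example an RDP. Then, there is a finite extension $R\subset S$, where $S$ is
a regular local ring.
\end{Corollary}

There is no assumption on the characteristic or on the residue field, and the
proof uses no equations. Imperfect residue fields are needed for the next
corollary, even if the ground field is algebraically closed. It is well-known
over the complex numbers \cite[Proposition 9.3]{GKKP}.

\begin{Corollary}\label{cor:codim2}
Let $X$ be a klt variety over a perfect field. Then, outside a closed subset of
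codimension at least three, $X$ is the coarse moduli space of a smooth algebraic
stack with finite diagonal that is isomorphic to $X$ over the smooth locus.
\end{Corollary}

\subsection{Finite reflexive modules}
By a \emph{singularity}, we mean an excellent, henselian, and normal local
domain $R$. A \emph{cover} of $R$ is a finite extension $R\subset S$ with $S$ a
normal domain, which is then local. A reflexive $R$-module $M$ \emph{becomes
free} over $S$ if the reflexive hull of $M\otimes_RS$ is a free $S$-module.

For $f\in\mathbb{N}[t]$, we define $f(M)$ using direct sums and reflexive tensor
powers. As in the work of Weil and Nori \cite{Nori}, we say that $M$ is
\emph{finite} if $f(M)\cong g(M)$ for some $f\neq g$. Nori proved that a finite
vector bundle on a connected and reduced proper scheme over a field, with a
rational point, is trivialized by a torsor under a finite group scheme. The key
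step of this article is the following local analog, which holds in every
dimension.

\begin{Theorem}\label{thm:nori}
A finite reflexive module over a singularity becomes free over some cover.
\end{Theorem}

Nori's proof uses semistability, which is not available here. We apply geometric
invariant theory to the frame bundle instead. This needs neither a ground field
nor a Frobenius morphism. The next result supplies us with finite modules.

\begin{Theorem}\label{thm:finite}
A log terminal surface singularity has only finitely many indecomposable
reflexive modules up to isomorphism.
\end{Theorem}

This is classical in characteristic zero \cite{Herzog, Auslander, Esnault} and
for RDPs over algebraically closed fields \cite{AV}. We need it in mixed
characteristic and for arbitrary residue fields, and so we include a proof. It
combines known techniques: plt blow-ups as in \cite{Xu}, Langton's elementary
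modifications \cite{Langton}, and vector bundles on weighted projective lines
\cite{GL}.

\subsection{From covers to stacks}
The cover provided by Theorem \ref{thm:nori} is not regular in general. We show
that it nevertheless determines a regular stack, which we then slice in the
spirit of \cite{KV}.

\begin{Theorem}\label{thm:equivalence}
For a surface singularity $R$, the following are equivalent:
\begin{enumerate}
\item There is a cover over which all reflexive $R$-modules become free.
\item $\Spec R$ has a quotient presentation.
\item $R$ has a regular cover.
\end{enumerate}
\end{Theorem}

Frame bundles are a standard tool for presenting stacks \cite{EHKV}. For log
terminal singularities in characteristic zero, Satriano and Usatine \cite{SU}
constructed crepant resolutions by smooth Artin stacks in every dimension. These
may have stabilizers of positive dimension.

\subsection{Stabilizers and the McKay correspondence}
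Let $R$ be a log terminal surface singularity with algebraically closed residue
field $k$. The stabilizer of the closed point of $\cX$ is a finite group scheme
$G$ over $k$, and we write $|G|$ for its length. It takes over the role of
Klein's group. Recall that $R$ is a \emph{splinter} if it is a direct summand of
each of its finite extensions.

\begin{Theorem}\label{thm:stabilizer}
Let $R$ and $G$ be as above.
\begin{enumerate}
\item There is a regular cover of degree $|G|$, and $|G|$ divides the degree of
every regular cover. In particular, $R$ is regular if and only if $G$ is trivial.
\item The \'etale fundamental group of the punctured spectrum of $R$ is $G(k)$.
\item There is an injection $\rho\mapsto M_\rho$ from the irreducible
representations of $G$ to the indecomposable reflexive $R$-modules, such that
$\rk M_\rho$ is the dimension of the projective cover of $\rho$. Summing over
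all indecomposable reflexive modules, we have
\begin{equation}\label{eq:bound}
|G|\,\leq\,\sum_M(\rk M)^2.
\end{equation}
\item The following are equivalent: $G$ is linearly reductive, $R$ is a
splinter, $\rho\mapsto M_\rho$ is bijective, and equality holds in
\eqref{eq:bound}.
\end{enumerate}
\end{Theorem}

Assertion (2) refines the finiteness theorem of Carvajal-Rojas and Yasuda
\cite{CY}. For an RDP over $k$, the indecomposable reflexive modules correspond
to the vertices of the affine Dynkin diagram, and their ranks are the usual
labels \cite{AV}. In this case, (3) is a McKay correspondence in all
characteristics, and the right hand side of \eqref{eq:bound} is the order of the
complex group of the same type. We do not compute $G$ in the wild cases.

\subsection*{Conventions}
Reflexive modules are finitely generated. A surface or surface singularity is
\emph{log terminal} if its complete local rings are klt in the sense of
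\cite[Definition 2.8]{Kollar}. For a singularity $R$, we denote the residue
field by $k$ and we set $X:=\Spec R$. Since $R$ is henselian, indecomposable
finitely generated modules have local endomorphism rings and the Krull--Schmidt
theorem holds. If $\dim R=2$, then reflexive $R$-modules are the same as vector
bundles on the punctured spectrum.

\tableofcontents

\section{Trivializing finite modules:~Theorem \ref{thm:nori}}

We use two results from geometric invariant theory. The first is due to Seshadri
\cite[Theorem 3]{Seshadri}, see also \cite[Theorems 5.3.1, 9.1.4, and
9.7.5]{Alper}. The second is the Hilbert--Mumford criterion
\cite[Theorem 1.4]{Kempf}.

\begin{Theorem}\label{thm:git}
Let $R$ be a Noetherian ring and let $\GL_n$ act on a finitely generated
$R$-algebra $A$ with $A^{\GL_n}=R$.
\begin{enumerate}
\item The morphism $\Spec A\to\Spec R$ is surjective, and any two orbit closures
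in a geometric fiber meet.
\item If an orbit in a geometric fiber is not closed, then its closure contains
a point that is fixed by a non-trivial cocharacter $\GG_m\to\GL_n$.
\end{enumerate}
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{thm:nori}]
Let $M$ be reflexive of rank $n\geq1$ with $f(M)\cong g(M)$ and $f\neq g$. Let
$U\subseteq X$ be the locus where $M$ is locally free, whose complement has
codimension at least two. Let $P\to U$ be the frame bundle of $M|_U$ and set
$A_\infty:=\Gamma(P,\OO_P)$. This is a domain with a $\GL_n$-action, and its
ring of invariants is $\Gamma(U,\OO_U)=R$.

Let $V$ be the standard representation of $\GL_n$. The pullback of $M$ to $P$ is
equivariantly isomorphic to $V\otimes\OO_P$. Thus, we obtain an equivariant
isomorphism
$$
\varphi\,\colon\, f(V)\otimes A_\infty\,\to\, g(V)\otimes A_\infty.
$$
Cover $U$ by finitely many principal open sets $D(h_i)$ of $X$. Each
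$A_\infty[1/h_i]$ is a finitely generated $R$-algebra, and every element of
$A_\infty$ lies in a finitely generated $\GL_n$-stable submodule. Hence, there
is a finitely generated and $\GL_n$-stable $R$-subalgebra $A\subseteq A_\infty$
that contains the matrix entries of $\varphi$ and $\varphi^{-1}$ and that
satisfies $A[1/h_i]=A_\infty[1/h_i]$ for all $i$. For $Z:=\Spec A$, we have
$Z\times_XU=P$ and $A^{\GL_n}=R$.

Suppose that a point $z\in Z(\overline{k})$ of the closed fiber is fixed by a
non-trivial cocharacter. Then, $\varphi(z)$ is an isomorphism of
$\GG_m$-representations. If $\chi\in\ZZ[q^{\pm1}]$ denotes the character of $V$,
then we find $f(\chi)=g(\chi)$. This is impossible, since $\chi$ is not constant
and therefore transcendental over $\QQ$. By Theorem \ref{thm:git}, the fiber
$Z_{\overline{k}}$ is non-empty and all of its orbits are closed, and so it is a
single orbit. In particular, $\dim Z_k\leq n^2$.

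Let $z$ be a closed point of $Z_k$. Since $R$ is universally catenary and the
generic fiber of the integral scheme $Z$ has dimension $n^2$, the dimension
formula gives
$$
\dim\OO_{Z,z}\,=\,\dim R+n^2.
$$
Lift a system of parameters of $\OO_{Z_k,z}$ to $a_1,\dots,a_e\in\OO_{Z,z}$,
where $e\leq n^2$. The ring $B:=\OO_{Z,z}/(a_1,\dots,a_e)$ has dimension at
least $\dim R$. It is the local ring of a finite type $R$-scheme at an isolated
point of the closed fiber, and so it is finite over the henselian ring $R$ by
\cite[Tag 04GG]{Stacks}. Thus, some quotient domain of $B$ is a finite extension
of $R$, and we let $S$ be its normalization.

Over $U$, the $X$-morphism $\Spec S\to Z$ maps into $P$, that is, it trivializes
the pullback of $M$. By going down, the complement of the preimage of $U$ in
$\Spec S$ has codimension at least two. Hence, $M$ becomes free over $S$.
\end{proof}

\section{Reflexive modules over log terminal singularities:~Theorem \ref{thm:finite}}

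Completion preserves indecomposability over a henselian ring, and it detects
isomorphism. Thus, we may assume in this section that $R$ is complete, and also
that it is not regular. Let $U\subset X$ be the punctured spectrum.

The singularity $R$ is rational by \cite[Proposition 2.28]{Kollar}. We use the
following results of Lipman \cite[Proposition 1.2, Theorem 12.1, and
Proposition 17.1]{Lipman}. Normal modifications of a rational singularity have
rational singularities and are $\QQ$-factorial. On a resolution, a line bundle
of non-negative degree on all exceptional curves is globally generated and has
no $H^1$, and it is trivial if these degrees are zero.

\subsection{Extracting one curve}

\begin{Lemma}\label{lem:plt}
There is a projective birational morphism $Y\to X$ with $Y$ normal, whose
exceptional locus is an integral curve $C$, such that $(Y,C)$ is plt and
$(K_Y+C)\cdot C<0$.
\end{Lemma}

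\begin{proof}
Let $W\to X$ be a log resolution with exceptional curves $E_i$. The pullback of
$K_X$ is $K_W+\sum\delta_iE_i$ with all $\delta_i<1$. Choose $H=\sum h_iE_i$
with positive rational coefficients and $H\cdot E_i<0$ for all $i$. After
perturbing $H$, there is a $\lambda>0$ with $\delta_i+\lambda h_i\leq1$ for all
$i$ and with equality for exactly one index, say $i=0$.

A line bundle of positive degree on $E_0$ and of degree zero on the other $E_i$
is globally generated. It defines a contraction $W\to Y$ of all $E_i$ with
$i\neq0$. Let $C$ be the image of $E_0$ and write the pullback of $K_Y+C$ as
$K_W+E_0+\sum_{i\neq0}\delta_i'E_i$. Over $Y$, the divisor
$\sum_{i\neq0}(\delta_i+\lambda h_i-\delta_i')E_i$ is numerically equivalent to
$\lambda H$, and so it is effective by the negativity lemma. Thus,
$\delta_i'<1$ for all $i\neq0$ and $(Y,C)$ is plt. Finally,
$(K_Y+C)\cdot C=(1-\delta_0)C^2<0$.
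\end{proof}

We also need the local structure of $(Y,C)$. The arguments are standard, compare
\cite[Section 3.3]{Kollar}. We spell them out because $k$ may be imperfect.

\begin{Lemma}\label{lem:local}
The curve $C$ is regular. For every closed point $y\in C$, there are coprime
integers $m=m_y\geq1$ and $a$, as well as rational functions $u$ and $v$ on $Y$,
such that near $y$
\begin{enumerate}
\item $\operatorname{div}(u)=mC$ and $\operatorname{div}(v)\geq aC$, and
\item $v^m/u^a$ restricts to a uniformizer $\varpi$ of $\OO_{C,y}$.
\end{enumerate}
Moreover, $m_y=1$ if $Y$ is regular at $y$, and
\begin{equation}\label{eq:different}
(K_Y+C)\cdot C\,=\,\deg\omega_C+\sum_y\left(1-\frac{1}{m_y}\right)[k(y):k].
\end{equation}
\end{Lemma}

\begin{proof}
If $Y$ is regular at $y$, then blowing up $y$ shows that $C$ has multiplicity
one at $y$, because $(Y,C)$ is plt. In this case, we take $m=1$ and $a=0$.

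Otherwise, let $F_1,\dots,F_l$ be the curves over $y$ on the minimal resolution
$Y'$ of $Y$, and let $F_0$ be the strict transform of $C$. We compute
intersection numbers over $k(y)$ and we set $r_i:=h^0(\OO_{F_i})$ for $i\geq1$.
By rationality, $(K_{Y'}+F_i)\cdot F_i=-2r_i$, and by minimality,
$F_i^2\leq-2r_i$. The numbers $n_{ij}:=F_i\cdot F_j/r_i$ are integers. Near $y$,
the pullback of $K_Y+C$ is $K_{Y'}+\sum_{i\geq0}\epsilon_iF_i$ with
$\epsilon_0=1$. For $i\geq1$, we have $\epsilon_i>0$ by the negativity lemma and
$\epsilon_i<1$ since the pair is plt. Intersecting with $F_i$, we obtain
\begin{equation}\label{eq:convex}
\sum_{j\neq i}n_{ij}\epsilon_j\,=\,2+(1-\epsilon_i)F_i^2/r_i\,\leq\,2\epsilon_i
\qquad(i\geq1).
\end{equation}
In particular, $\epsilon_j\geq\epsilon_i/2$ whenever $F_j$ meets $F_i$.

Suppose that $F_i$ meets a curve $F_h$ with $\epsilon_h>\epsilon_i$. By
\eqref{eq:convex}, we have $n_{ih}=1$ and the remaining terms add up to less
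than $\epsilon_i$. Thus, $F_i$ meets at most one further curve $F_j$, and then
$n_{ij}=1$ and $\epsilon_j<\epsilon_i$. We start with a curve that meets $F_0$
and use that the fiber is connected. After renumbering, we find that
$F_0,F_1,\dots,F_l$ is a chain, in which all $r_i$ and all $F_i\cdot F_{i+1}$
are equal to one number $r$.

The divisor $F:=F_1+\dots+F_l$ satisfies $\chi(\OO_F)=r$ and $F\cdot F_i\leq0$
for $i\geq1$. Over $\OO_{Y,y}$, the line bundle $\OO(-F)$ is thus globally
generated and has no $H^1$. It follows that $H^0(\OO_F)=k(y)$, that $r=1$, and
that $F$ is the scheme-theoretic fiber over $y$. Since $F_0\cdot F=1$, the
finite morphism $F_0\to C$ is an isomorphism near $y$, and the maximal ideal of
$\OO_{C,y}$ is principal. Thus, $C$ is regular at $y$.

Next, consider sequences $x_0,\dots,x_{l+1}$ with $x_{i-1}+x_{i+1}=-F_i^2\,x_i$
for $1\leq i\leq l$. Any two of them satisfy
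\begin{equation}\label{eq:wronskian}
x_0x_1'-x_1x_0'\,=\,x_lx_{l+1}'-x_{l+1}x_l'.
\end{equation}
Let $\alpha$ be the sequence with $\alpha_l=1$ and $\alpha_{l+1}=0$. Then,
$m:=\alpha_0$ is positive and prime to $\alpha_1$. The divisor
$\sum_{i=0}^l\alpha_iF_i$ has degree zero on $F_1,\dots,F_l$, and so it is the
divisor of a function $u$ near the fiber. Choose an integral sequence $\gamma$
with $\alpha_0\gamma_1-\alpha_1\gamma_0=1$ and set $a:=\gamma_0$. By
\eqref{eq:wronskian}, we have $\gamma_{l+1}=1$. Thus,
$\OO(-\sum_{i=0}^l\gamma_iF_i)$ has degrees $0,\dots,0,1$ on $F_1,\dots,F_l$,
and it has a section $v$ that generates it at $F_0\cap F_1$. Near this point,
the divisor of $v^m/u^a$ is $F_1$. This proves (1) and (2).

Finally, set $\epsilon_{l+1}:=0$. By the equality in \eqref{eq:convex}, the
numbers $1-\epsilon_i$ also form a sequence as above. Comparing it with $\alpha$
via \eqref{eq:wronskian}, we find $\epsilon_1=1-1/m$. Now, \eqref{eq:different}
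follows from adjunction on $Y'$.
\end{proof}

\subsection{A stacky curve}
Let $N$ be the least common multiple of the $m_y$, so that $NC$ is Cartier.
Consider the finitely generated graded $\OO_Y$-algebra
$$
\cT\,:=\,\bigoplus_{i\in\ZZ}\OO_Y(-iC)\,t^{-i},
$$
where $t$ has degree $-1$, and set $\cB:=\cT/t\cT$. This is a sheaf of domains,
whose graded pieces are torsion-free of rank one on $C$. At a closed point
$y\in C$, let $w$ and $s$ be the classes of $ut^{-m}$ and $vt^{-a}$. Then, $w$
is a unit and we obtain a graded homomorphism
\begin{equation}\label{eq:chart}
\OO_{C,y}[w^{\pm1},s]/(s^m-\varpi w^a)\,\to\,\cB_y.
\end{equation}
Since $a$ and $m$ are coprime, the source is free of rank one in each degree.
Thus, \eqref{eq:chart} is injective, finite, and birational. The source is
regular, as it becomes a Laurent polynomial ring over a field both modulo $s$
and after inverting $s$. Hence, \eqref{eq:chart} is an isomorphism. Since
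$\cT/t\cT$ and $\cT[1/t]=\OO_U[t^{\pm1}]$ are regular, so is $\cT$. We set
$$
\cC\,:=\,[\Spec_C\cB/\GG_m]\quad\subset\quad\cY\,:=\,[\Spec_Y\cT/\GG_m].
$$
Then, $\cY$ is a regular stack and $\cC$ is a Cartier divisor with complement
$U$. Pushforward to $Y$ takes the part of degree zero, and so it is exact and
preserves coherence. Homogeneous primes of $\cT$ have height at most two, and so
reflexive coherent sheaves on $\cY$ are locally free. In particular, every
vector bundle on $U$ extends to $\cY$.

Setting $w=1$ in \eqref{eq:chart}, we see that $c\colon\cC\to C$ is the root
stack of order $m_y$ at each $y$. Let $\cD_y$ be the divisor $s=0$. Degrees of
vector bundles on $\cC$ lie in $\frac1N\ZZ$. Slopes $\mu$, stability, and
Harder--Narasimhan filtrations are defined as for curves. We set
$$
L\,:=\,\OO_\cY(-\cC)|_\cC,\qquad
\omega\,:=\,c^*\omega_C\Big(\sum_y(m_y-1)\cD_y\Big).
$$
Then, $d:=\deg L=-C^2$ is positive, and $\kappa:=-\deg\omega$ is positive by
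Lemma \ref{lem:plt} and \eqref{eq:different}.

Near $y$, a vector bundle $V$ on $\cC$ is a sum of line bundles $\OO(j\cD_y)$,
and $c_*\OO(j\cD_y)=\OO(\lfloor j/m_y\rfloor y)$. It follows that
$(c_*V)^\vee\otimes\omega_C=c_*(V^\vee\otimes\omega)$. By Serre duality on $C$,
the space $\Ext^1(V,W)$ is dual to $\Hom(W,V\otimes\omega)$ for vector bundles
$V$ and $W$. Thus,
\begin{equation}\label{eq:vanishing}
\Ext^1(V,W)\,=\,0\qquad\text{if}\qquad\mu_{\min}(W)>\mu_{\max}(V)-\kappa.
\end{equation}

\begin{Lemma}\label{lem:curve}
There are only finitely many indecomposable vector bundles on $\cC$ whose slope
lies in a given bounded interval.
\end{Lemma}

\begin{proof}
Let $V$ be indecomposable and let $W\subseteq V$ be a stable subbundle of
maximal slope. By \eqref{eq:vanishing}, $W$ is a direct summand, and so $V$ is
stable.

We may assume that the interval has length less than $\kappa$. Let
$V_1,\dots,V_e$ be pairwise non-isomorphic stable bundles with slopes in this
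interval, ordered by increasing slope. Then, $\Ext^1(V_i,V_j)=0$ for all $i,j$
and $\Hom(V_i,V_j)=0$ for $i>j$. The matrix of Euler characteristics
$\chi(V_i,V_j)$ is thus triangular with non-zero diagonal entries. Hence, the
additive functions $\chi(V_i,-)$ on coherent sheaves are linearly independent.

On the other hand, the Grothendieck group of coherent sheaves is generated by
$\OO_\cC$ and the simple torsion sheaves. There are $m_y$ simple sheaves at $y$,
and if $m_y=1$, then $\chi(V,k(y))=\rk V\cdot[k(y):k]$. Therefore,
$e\leq2+\sum_{m_y>1}m_y$.
\end{proof}

\subsection{Extending reflexive modules}

\begin{Lemma}\label{lem:langton}
Every vector bundle on $U$ extends to a vector bundle $\cM$ on $\cY$, such that
all Harder--Narasimhan slopes of $\cM|_\cC$ lie in $[0,d)$.
\end{Lemma}

\begin{proof}
Let $\cM$ be any extension and set $V:=\cM|_\cC$. After twisting by a multiple
of $\cC$, we have $\mu_{\max}(V)<d$. If $\mu_{\min}(V)<0$, then let $V''=V/V'$
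be the Harder--Narasimhan quotient of minimal slope. The kernel $\cM'$ of
$\cM\to V''$ is another locally free extension, and there is an exact sequence
$$
0\,\to\,V''\otimes L\,\to\,\cM'|_\cC\,\to\,V'\,\to\,0.
$$
Thus, the maximal slope of $\cM'|_\cC$ is still less than $d$, and its minimal
slope is larger than $\mu_{\min}(V)$. Since the rank is fixed, all slopes lie in
a discrete set, and we are done after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\cM$ and $\cN$ be as in Lemma \ref{lem:langton} and set
$\cF:=\cM^\vee\otimes\cN$. By \eqref{eq:vanishing}, we have
$H^1(\cC,\cF|_\cC\otimes L^i)=0$ for all $i\geq1$. Since $-C$ is ample over $X$,
Serre vanishing on $Y$ shows that $H^1(\cY,\cF(-i\cC))=0$ for all large
multiples $i$ of $N$. By descending induction, this also holds for $i=1$. Hence,
$$
\Hom(\cM,\cN)\,\to\,\Hom(\cM|_\cC,\cN|_\cC)
$$
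is surjective.

Suppose that $\cM$ extends an indecomposable reflexive module $M$. Then,
$\End(\cM)\subseteq\End_R(M)$ is a finite $R$-algebra without non-trivial
idempotents, and so it is local. Its quotient $\End(\cM|_\cC)$ is local, too,
and so $\cM|_\cC$ is indecomposable. Moreover, an isomorphism
$\cM|_\cC\cong\cN|_\cC$ lifts to a morphism $\cM\to\cN$, which is an isomorphism
because $Y$ is proper over the local scheme $X$. Thus, $M$ is determined by an
indecomposable bundle on $\cC$ with slope in $[0,d)$, and we conclude by Lemma
\ref{lem:curve}.
\end{proof}

\section{Regular stacks and regular covers:~Theorem \ref{thm:equivalence}}

\subsection{Properties of quotient presentations}

\begin{Proposition}\label{prop:properties}
Let $Z$ be a quotient presentation of a surface $X$ and set $\cX:=[Z/\GL_n]$.
Let $U\subseteq X$ be the complement of a finite set as in \emph{(Q2)}.
\begin{enumerate}
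\item $\cX$ is regular, has finite diagonal, and has coarse moduli space $X$.
\item Restriction is an equivalence from vector bundles on $\cX$ to vector
bundles on $U$.
\item Let $\cX'$ be the stack of a second quotient presentation or, if
$X=\Spec R$ is a singularity, the spectrum of a regular cover. Then, there is an
$X$-morphism $\cX'\to\cX$, which is unique up to unique isomorphism.
\item $\cX$ does not depend on $Z$, and $\cX\to X$ is an isomorphism over $X_\reg$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) The stack is regular because $Z$ is, and its diagonal is finite by (Q1). By
\cite{KM}, it has a coarse moduli space. This is integral, separated and of
finite type over $X$, bijective on geometric points, and birational to $X$. It
equals $X$ by Zariski's main theorem.

(2) The fibers of $Z\to X$ have dimension $n^2$. By the dimension formula, those
over $X\setminus U$ have codimension two in $Z$, and so restriction is fully
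faithful. A vector bundle on $U$ extends to a reflexive sheaf on $\cX$. As $Z$
is regular, this sheaf is locally free at the generic points of these fibers.
Each fiber is a single point of $\cX$, and so the sheaf is locally free
everywhere.

(3) In the first case, we shrink $U$ so that it works for both presentations.
The tautological bundle of rank $n$ on $U\subseteq\cX$ pulls back to $\cX'_U$.
It extends uniquely to a vector bundle on $\cX'$, by (2) or because reflexive
modules over a two-dimensional regular local ring are free. The frame bundle of
this extension is regular, and outside codimension two, it maps equivariantly to
$Z$. Since $Z$ is affine over $X$, this map extends uniquely. We obtain an
$X$-morphism $\cX'\to\cX$, and every $X$-morphism arises in this way.

(4) The first claim follows from (3). For the second, we compare $Z$ over
$X_\reg$ with the presentation $\GL_1\times X_\reg$.
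\end{proof}

\begin{Lemma}\label{lem:orbit}
Let $\GL_n$ act on a reduced scheme $O$ of finite type over a field, such that
$[O/\GL_n]$ has only one point. Then, $O$ is regular.
\end{Lemma}

\begin{proof}
Regularity is local for the smooth topology. Thus, whether $O$ is regular at a
point depends only on the image of this point in $[O/\GL_n]$, and $O$ is regular
at its generic points.
\end{proof}

\subsection{Constructing the stack}
For the rest of this section, $R$ is a surface singularity with punctured
spectrum $U$.

\begin{Proposition}\label{prop:construction}
Let $S$ be a cover over which all reflexive $R$-modules become free. Let $M$ be
a reflexive $R$-module that has $S$ as a direct summand, and let $P\to U$ be its
frame bundle. Then, $\Spec\Gamma(P,\OO_P)$ is a quotient presentation of $X$.
\end{Proposition}

\begin{proof}
We first construct a groupoid. The punctured spectrum $U_S$ of $S$ is finite and
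faithfully flat over the regular one-dimensional scheme $U$. We set
$$
T\,:=\,\Gamma(U_S\times_UU_S,\,\OO).
$$
With respect to either projection, the $S$-module $T$ is the reflexive hull of
the pullback of the reflexive $R$-module $S$. By assumption, it is free. Then,
$T\otimes_ST$ is free over $S$, too, and so it is the ring of functions on
$U_S\times_UU_S\times_UU_S$. Taking global sections in the groupoid
$U_S\times_UU_S\rightrightarrows U_S$, we thus obtain a finite locally free
groupoid
$$
\Spec T\,\rightrightarrows\,\Spec S.
$$
The groupoid axioms hold because they hold over $U$ and all rings involved are
torsion-free over $R$. By Artin's theorem \cite[Tag 06FI]{Stacks}, the quotient
$\cX$ is an algebraic stack. It is of finite type over $X$ and has finite
diagonal, and $\nu\colon\Spec S\to\cX$ is finite, flat, and surjective. The
preimage of $U$ in $\cX$ is $U$, and we write $j\colon U\to\cX$ for the
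inclusion.

If $\cF$ is a vector bundle on $U$, then $\nu^*j_*\cF$ corresponds to the
$S$-module $\Gamma(U_S,\cF)$ by flat base change. This module is free by
assumption, and so
\begin{equation}\label{eq:extension}
j_*\cF\text{ is a vector bundle on }\cX\text{ for every vector bundle }\cF\text{ on }U.
\end{equation}
Similarly, $\cE=j_*j^*\cE$ for every vector bundle $\cE$ on $\cX$. In
particular, $\cM:=j_*(M|_U)$ is a vector bundle that has
$\cP:=\nu_*\OO_{\Spec S}$ as a direct summand. Let $n$ be its rank and let
$Z\to\cX$ be its frame bundle, so that $\cX=[Z/\GL_n]$.

Next, we show that $Z$ is affine. The stabilizer of a geometric point of $\cX$
acts freely on the non-empty fiber of $\nu$, because $\Spec S$ is a scheme.
Hence, it acts faithfully on the fibers of $\cP$ and of $\cM$, and so $Z$ is an
algebraic space. It has a finite and faithfully flat cover by
$Z\times_\cX\Spec S\cong\GL_{n,S}$. Thus, $Z$ is an affine scheme by
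\cite[Tag 03BM]{Stacks}. It is integral, and it is surjective and of finite type
over $X$. The complement of $P=Z\times_XU$ has codimension two, as we see on
$\GL_{n,S}$.

Condition (Q2) is clear, and the morphism in (Q1) is finite since $\cX$ has
finite diagonal. The ring of invariants of $Z$ is $\Gamma(\cX,\OO_\cX)=R$. All
orbits in the geometric fibers have dimension $n^2$, and so they are closed. By
Theorem \ref{thm:git}, each geometric fiber is a single orbit, which proves (Q1).

It remains to show that $Z$ is regular, for then $Z=\Spec\Gamma(P,\OO_P)$ by
normality. The open subscheme $P$ is smooth over $U$ and hence, regular. Let
$\cG\subset\cX$ be the reduced complement of $U$, with ideal sheaf $\cI$. Its
preimage in $Z$ is $O:=(Z_k)_{\mathrm{red}}$, which is regular by Lemma
\ref{lem:orbit}.

The unit section of $\cP$ vanishes nowhere, and so the evaluation map
$\cP^\vee\otimes\cI\to\cI$ is surjective. Its source is a coherent module over
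the algebra $\cP$, that is, the pushforward of a finitely generated $S$-module.
Hence, it is a quotient of some $\cP^{\oplus e}$, and we obtain an exact sequence
$$
0\,\to\,\cK\,\to\,\cP^{\oplus e}\,\to\,\OO_\cX\,\to\,\OO_\cG\,\to\,0.
$$
Since $j_*j^*$ is left exact, we have $\cK=j_*j^*\cK$. By \eqref{eq:extension},
$\cK$ is a vector bundle. For $z\in O$, the regular local ring $\OO_{O,z}$ thus
has finite projective dimension over $\OO_{Z,z}$. Then, the same is true for its
residue field, and so $\OO_{Z,z}$ is regular.
\end{proof}

\subsection{Slicing}

\begin{Proposition}\label{prop:slice}
Let $Z$ be a quotient presentation of $X=\Spec R$, and let
$\cG\subset\cX=[Z/\GL_n]$ be the reduced closed fiber. Then, there is a regular
cover $S$ of $R$, such that $\Spec S\times_\cX\cG$ is the spectrum of a finite
field extension of $k$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:orbit}, $O:=(Z_k)_{\mathrm{red}}$ is regular. At a closed
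point $z\in O$, the regular local rings $\OO_{O,z}$ and $\OO_{Z,z}$ have
dimensions $n^2$ and $n^2+2$. Lift a regular system of parameters of $\OO_{O,z}$
to $a_1,\dots,a_{n^2}\in\OO_{Z,z}$. These elements are part of a regular system
of parameters, and so
$$
S\,:=\,\OO_{Z,z}/(a_1,\dots,a_{n^2})
$$
is regular of dimension two. By construction, $\Spec S\times_ZO=\Spec k(z)$. In
particular, $z$ is isolated in the closed fiber of $\Spec S\to X$, and so $S$ is
finite over $R$ by \cite[Tag 04GG]{Stacks}. The map $R\to S$ is injective
because both rings are domains of dimension two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
Proposition \ref{prop:construction} with $M=S$ gives $(1)\Rightarrow(2)$, and
Proposition \ref{prop:slice} gives $(2)\Rightarrow(3)$. Finally,
$(3)\Rightarrow(1)$ holds since reflexive modules over a two-dimensional regular
local ring are free.
\end{proof}

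\section{Log terminal surfaces as quotients:~Theorem \ref{thm:main}}

We begin with the local statement.

\begin{proof}[Proof of Corollary \ref{cor:cover}]
By Theorem \ref{thm:finite}, we can form the direct sum $M$ of all
indecomposable reflexive $R$-modules. By the Krull--Schmidt theorem, the split
Grothendieck group of reflexive modules is free of finite rank, and modules with
the same class are isomorphic. The classes of the reflexive tensor powers of $M$
therefore satisfy a non-trivial linear relation over $\ZZ$. Separating the
positive and negative coefficients, we see that $M$ is finite.

By Theorem \ref{thm:nori}, $M$ becomes free over some cover. This cover is a
local ring, and so all summands of $M$ become free over it. Thus, all reflexive
$R$-modules do, and we conclude by Theorem \ref{thm:equivalence}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:properties}, we only have to find a quotient
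presentation, and we may assume that $X$ is not regular. For each of the
finitely many singular points $x\in X$, let $R_x$ be the henselization of
$\OO_{X,x}$. By Corollary \ref{cor:cover}, it has a regular cover $S_x$.

The $R_x$-module $S_x$ descends to a coherent sheaf on a connected affine
\'etale neighborhood $X'$ of $x$ with trivial residue field extension. The
normalization $X''$ of $X$ in the function field of $X'$ is finite over $X$ and
contains $X'$ as an open subscheme. We extend the sheaf to $X''$, push it
forward to $X$, and take the reflexive hull. Since $\Spec R_x$ is a connected
component of $X''\times_X\Spec R_x$, the stalk at $x$ of the resulting sheaf has
$S_x$ as a direct summand after henselization. Let $\cE$ be the direct sum of
these sheaves over all $x$.

The sheaf $\cE$ is locally free on $X_\reg$. Let $P\to X_\reg$ be its frame
bundle, let $q\colon P\to X$ be the structure morphism, and set
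$$
Z\,:=\,\Spec_X q_*\OO_P.
$$
This is an integral scheme with a $\GL_n$-action, which equals $P$ over
$X_\reg$. By flat base change and Proposition \ref{prop:construction},
$Z\times_X\Spec R_x$ is a quotient presentation of $\Spec R_x$. The schemes
$X_\reg$ and $\Spec R_x$ form an fpqc covering of $X$. By descent, $Z$ is
regular, it is surjective and of finite type over $X$, and it satisfies (Q1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:codim2}]
There are finitely many singular points $\xi\in X$ of codimension two. By
Theorem \ref{thm:main}, each $\Spec\OO_{X,\xi}$ has a quotient presentation. It
spreads out to an integral $\GL_n$-scheme $Z_\xi$ that is affine, surjective,
and of finite type over an open neighborhood $X_\xi$ of $\xi$, that satisfies
(Q1), and that is a torsor outside the closure of $\xi$. The image of the
singular locus of $Z_\xi$ is constructible and contains no generization of
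$\xi$. After shrinking $X_\xi$, we may thus assume that $Z_\xi$ is smooth. We
may also assume that the singular locus of $X_\xi$ is the closure of $\xi$ and
that $X_\xi$ meets no other component of the singular locus of $X$.

The stacks $[Z_\xi/\GL_n]$ then glue with $X_\reg$ along open subschemes. The
coarse moduli space of the result is $X_\reg\cup\bigcup_\xi X_\xi$, by the
argument for Proposition \ref{prop:properties}(1). This open set contains all
points of codimension at most two.
\end{proof}

\section{The stabilizer group scheme:~Theorem \ref{thm:stabilizer}}

In this section, $R$ is a log terminal surface singularity with algebraically
closed residue field $k$, punctured spectrum $U$, and canonical stack
$\cX=[Z/\GL_n]$. The reduced closed fiber of $Z$ is the orbit $\GL_n/G$, and so
the reduced closed fiber of $\cX$ is $\cG=BG$. A morphism between vector bundles
on $\cX$ is an isomorphism if it is one on $\cG$.

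\begin{proof}[Proof of Theorem \ref{thm:stabilizer}]
(1) Let $S$ be a regular cover and let $\nu\colon\Spec S\to\cX$ be the morphism
from Proposition \ref{prop:properties}. It is finite and surjective. It is also
flat, because its base change $\GL_{n,S}\to Z$ is a finite surjection of regular
integral schemes. Thus, we can compute the degree of the cover over $BG$. The
preimage of $BG$ is a finite $k$-scheme of some length $e$, and its degree over
$BG$ is $e\cdot|G|$. For the cover from Proposition \ref{prop:slice}, we have
$e=1$. We fix this cover for the rest of the proof.

(2) By Proposition \ref{prop:properties}(2), a finite \'etale algebra on $U$
extends uniquely to a finite locally free algebra on $\cX$. Its discriminant is
a unit outside codimension two and hence, everywhere. Thus, $U$ and $\cX$ have
the same finite \'etale covers. All fiber powers of $\Spec S$ over $\cX$ are
finite over the henselian ring $R$, and so their finite \'etale covers are the
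same as those of their restrictions to $\cG$. By descent, $\cX$ and $BG$ have
the same finite \'etale covers, and these correspond to finite $G(k)$-sets.

(3) Let $\cQ:=(\nu_*\OO_{\Spec S})^\vee$. The functor
$$
\cF\,\mapsto\,\Hom(\cQ,\cF)\,=\,\Gamma(\Spec S,\nu^*\cF)
$$
is exact and faithful. Thus, $\cQ$ is a projective generator of the category of
coherent sheaves on $\cX$. Since $\nu^{-1}(BG)=\Spec k$, the restriction
$\cQ|_\cG$ is the group algebra of $G$. It is isomorphic to
$\bigoplus_\rho P_\rho^{\oplus\dim\rho}$, where $P_\rho$ denotes the projective
cover of $\rho$.

Let $\cQ'$ be an indecomposable summand of $\cQ$. By Proposition
\ref{prop:properties}(2), its endomorphism ring is that of an indecomposable
reflexive module, and so it is local. By projectivity, it surjects onto
$\End(\cQ'|_\cG)$. Hence, $\cQ'|_\cG$ is indecomposable, that is, it is some
$P_\rho$, and every $\rho$ occurs. Again by projectivity, two summands with
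isomorphic restrictions are isomorphic. We denote the summand belonging to
$\rho$ by $\cQ_\rho$ and we set $M_\rho:=\Gamma(U,\cQ_\rho)$. These modules are
indecomposable and pairwise non-isomorphic, and
$$
|G|\,=\,\sum_\rho\dim\rho\cdot\dim P_\rho\,\leq\,\sum_\rho(\rk M_\rho)^2
\,\leq\,\sum_M(\rk M)^2.
$$

(4) Suppose that $G$ is linearly reductive. For the trivial representation
$\mathbf{1}$, we then have $\cQ_{\mathbf{1}}|_\cG\cong\OO_\cG$. This isomorphism
lifts to an isomorphism $\cQ_{\mathbf{1}}\cong\OO_\cX$. Thus, $\OO_\cX$ is
projective, and then, so is every vector bundle. Every indecomposable vector
bundle is therefore a summand of some $\cQ^{\oplus e}$, and so
$\rho\mapsto M_\rho$ is bijective. As $P_\rho=\rho$, equality holds in
\eqref{eq:bound}.

Next, let $S'$ be any cover. It extends from $U$ to a finite locally free
algebra $\mathcal{S}'$ on $\cX$, whose unit section vanishes nowhere. The dual
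surjection $\mathcal{S}'^\vee\to\OO_\cX$ splits by projectivity, and so
$R\subset S'$ splits. Every finite extension of $R$ maps to a cover, and so $R$
is a splinter.

Conversely, equality in \eqref{eq:bound} implies that $\rho\mapsto M_\rho$ is
bijective. If this map is bijective or if $R$ is a splinter, then $\OO_\cX$ is a
direct summand of $\cQ$. Restricting to $\cG$, we see that the trivial
representation is projective, that is, $G$ is linearly reductive.
\end{proof}

\begin{Remark}
Suppose that $R=k[[u,v]]^H$, where the finite group scheme $H\subset\GL_{n,k}$
acts freely outside the closed point and fixes this point scheme-theoretically.
Then, $(\GL_n\times\Spec k[[u,v]])/H$ is a quotient presentation, and so
$G\cong H$. For a linear action of a linearly reductive $H$, we thus recover the
classical group and the usual McKay correspondence.

If $R$ is an RDP and $H$ is unipotent, then $k[[u,v]]$ is an indecomposable
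$R$-module by the proof of (3), and so $|H|\leq6$ by \cite{AV}. In particular,
the action of the group scheme $\mathbf{M}_2$ of length $9$ that is used in
\cite{Torsors} for $E_8^1$ in characteristic $3$ cannot fix the closed point in
the scheme-theoretic sense.
\end{Remark}

\end{document}
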